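\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\pa}{\partial_\alpha}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[The Time of Stability for the Euler-Poisson System]{The Sharp Time of Stability of a Self-Gravitating Incompressible Fluid with Free Boundary}
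\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A planar body of ideal, incompressible, irrotational fluid, held together by its own gravity and without surface tension, is in equilibrium when it is a disc. Bieri, Miao, Shahshahani, and Wu proved that perturbations of size $\ep$ persist for a time $c\ep^{-2}$. We show that they remain of size $\ep$ for a time $c\ep^{-3}$ and remain small for a time $c\ep^{-3}\log(1/\ep)$, and that both time scales are optimal. In particular the disc is nonlinearly unstable: there are data of size $\ep$ in an arbitrarily high Sobolev norm for which one fixed Sobolev norm reaches size $\ep^{-1}$ by time $C\ep^{-3}\log(1/\ep)$. For centrally symmetric data the lifespan is at least $c\ep^{-4}$. The main ingredient is an explicit computation of the normal form by means of the Schwarz function of the boundary. It shows that all nontrivial four-wave resonances cancel, but that the boundary particles undergo a nonuniform drift of size $\ep^3$.
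\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega(t)\subset\mathbb R^2=\mathbb C$ be a bounded simply connected region, filled with an ideal fluid of unit density and surrounded by vacuum. The boundary moves with the fluid, and the velocity $\mathbf v$ and pressure $P$ obey the Euler-Poisson system
\begin{equation}\label{EP}
\begin{cases}
\mathbf v_t+(\mathbf v\cdot\nabla)\mathbf v=-\nabla P-\displaystyle\iint_{\Omega(t)}\frac{\mathbf x-\mathbf y}{|\mathbf x-\mathbf y|^2}\,d\mathbf y&\text{in }\Omega(t),\\
\operatorname{div}\mathbf v=\operatorname{curl}\mathbf v=0&\text{in }\Omega(t),\\
P=0&\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
A disc at rest is a solution. Bieri, Miao, Shahshahani, and Wu \cite[Theorem 1.1]{BMSW} proved that a smooth perturbation of size $\ep$ exists and stays of size $\ep$ for a time $c\ep^{-2}$. In this paper we determine the true time of stability.

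To state the results we pass to the boundary. The area is conserved and the center of mass moves with constant velocity \cite[Proposition 3.4]{BMSW}. We therefore assume throughout that $|\Omega(t)|=\pi$ and that the center of mass rests at the origin. We also rescale time by the factor $\sqrt\pi$. By \cite[Lemma 3.1]{BMSW}, a counterclockwise Lagrangian parametrization $z(t,\al)$ of $\partial\Omega(t)$ then solves
\begin{equation}\label{zeq}
\bar z_{tt}-i\mathfrak a\bar z_\al=-\tfrac12(I-H)\bar z,\qquad H\bar z_t=\bar z_t,
\end{equation}
where $\mathfrak a$ is real and $H$ is the Hilbert transform of $\Omega(t)$. Let $Z(t,\cdot):\mathbb D\to\Omega(t)$ be the Riemann mapping with $Z(t,0)=0$ and $Z_w(t,0)>0$, and let $V=\bar{\mathbf v}\circ Z$. We measure the distance from equilibrium, on the circle $w=e^{i\al}$, by
\[
\cN_s(t)=\|Z(t)-w\|_{H^s}+\|V(t)\|_{H^{s-1/2}} .
\]
In the following three theorems $s_*$ is one sufficiently large absolute constant. Constants without a subscript are absolute.

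\begin{theorem}\label{thm:long}
Let $s\ge s_*$ and $0<\ep\le\ep_s$. For smooth data with $\cN_{s_*}(0)\le\ep$, the solution of \eqref{zeq} exists and is smooth for $0\le t\le c\,\ep^{-3}\log(1/\ep)$. On this interval
\[
\cN_{s_*}(t)\le\ep^{1/2},\qquad \cN_s(t)\le C_s\,\cN_s(0)\,e^{C_s\ep^3t}.
\]
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $s\ge s_*$ and $0<\ep\le\ep_s$. There are data with $\cN_s(0)\le C_s\ep$, for which $Z$ and $V$ are polynomials, and a time $T\le C_s\ep^{-3}\log(1/\ep)$, such that the solution is smooth on $[0,T]$ and
\[
\cN_s(t)\ge c_s\,\ep\, e^{\ep^3t}\quad(0\le t\le T),\qquad \cN_{s_*}(T)\ge c\,\ep^{-1}.
\]
\end{theorem}

\begin{theorem}\label{thm:even}
Suppose that the data are smooth, that $\cN_{s_*}(0)\le\ep\le c$, and that $\Omega(0)=-\Omega(0)$ and $\mathbf v(0,-\mathbf x)=-\mathbf v(0,\mathbf x)$. Then the solution exists and satisfies $\cN_{s_*}(t)\le C\ep$ for $0\le t\le c\,\ep^{-4}$.
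\end{theorem}

\begin{remark}
Let $T_s(\ep)$ be the supremum of the times up to which all smooth solutions with $\cN_s(0)\le\ep$ exist and satisfy $\cN_{s_*}\le1$. For every $s\ge s_*$ and small $\ep$, the first two theorems give
\[
c\,\ep^{-3}\log(1/\ep)\le T_s(\ep)\le C_s\,\ep^{-3}\log(1/\ep).
\]
Thus extra regularity of the data does not change the time scale. Likewise $\ep^{-3}$ is the exact time scale on which a bound $\cN_s\lesssim\ep$ holds.
\end{remark}

\begin{remark}
The data in \cite{BMSW} are $z=e^{i\al}+\ep f$ and $z_t=v_0+\ep g$. If $f$ and $g$ are bounded in $H^{s_*+2}$, the standard estimates for the Riemann mapping of a nearly circular domain give $\cN_{s_*}(0)\lesssim\ep$ in the center of mass frame. So Theorem \ref{thm:long} applies to these data.
\end{remark}

\begin{remark}
Optimality refers to the time for which solutions stay near the disc. We do not prove that a singularity forms after that time. We do not claim that Theorem \ref{thm:even} is optimal, and we have not tried to minimize $s_*$.
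\end{remark}

We next review related work. A priori estimates and local well-posedness for self-gravitating liquids under the Taylor sign condition are due to Lindblad and Nordgren \cite{LN} and Nordgren \cite{Nor}. The $\ep^{-2}$ bound of \cite{BMSW}, extended to constant vorticity in \cite{BMSW2}, is the longest that we know of for \eqref{EP}. For deep water gravity waves, the quadratic terms were removed by Wu \cite{Wu09}; see \cite{HIT} for the modified energy method. Dyachenko and Zakharov \cite{DZ} and Craig and Worfolk \cite{CW} found that the nontrivial four-wave resonances of that problem cancel. Berti, Feola, and Pusateri \cite{BFP} and Wu \cite{Wu20} turned this into a lifespan $\ep^{-3}$. The cancellation has been related to the simplicity of the equations on waves whose wave numbers have one sign \cite{Uss,Hydro,Sim}, and Section \ref{sec:nf} uses the same principle. Growth of Sobolev norms caused by a nonconstant transport term in the normal form, and its proof by a positive commutator, are ideas of Maspero and Murgante \cite{MM}. Langella, Maspero, Murgante, and Terracina \cite{LMMT} carried them out for water waves with nonzero constant vorticity, where the drift is quadratic and the time scale is $\ep^{-2}\log(1/\ep)$. Section \ref{sec:inst} follows their strategy, with a drift that appears one order later.

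We now describe the proof. The linear frequencies are $\pm\sqrt{|k|-1}$. A parity argument excludes all resonances among an odd number of waves. There are nontrivial four-wave resonances, for example $17=2+5+10$ and $\sqrt{16}+\sqrt1=\sqrt4+\sqrt9$, and the gravity term is nonlinear, so the water wave computations do not apply. Instead we write the boundary as $\bar z=S(z)$. The Laurent coefficients of the Schwarz function $S$ are the harmonic moments of the domain, familiar from Hele-Shaw flow \cite{Ric}. They obey explicit equations up to terms containing two factors of negative wave number. This gives the cancellation of the nontrivial resonances and also all the coefficients we need.

Low Sobolev norms are consequently stable well beyond the time $\ep^{-3}$. High norms are governed by the compression of the boundary by the flow. The mean drift of the boundary particles is a rigid rotation at order $\ep^2$, which leads to a quintic energy estimate and to Theorem \ref{thm:long}. At order $\ep^3$, however, the modes $k=3$ and $k=9$ produce a drift with three attracting points. If their squared amplitudes are in the ratio $2:7$, this pattern rotates with the fluid. A short wave is then compressed exponentially fast, and this proves Theorem \ref{thm:sharp}.

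\subsection{Organization of the paper}
Section \ref{sec:tools} contains the analytic tools. In Section \ref{sec:RM} we symmetrize the equations in Riemann mapping coordinates. The normal form is computed in Section \ref{sec:nf}, and the energy is constructed in Section \ref{sec:energy}. Theorems \ref{thm:long} and \ref{thm:even} are proved in Section \ref{sec:long}, and Theorem \ref{thm:sharp} in Section \ref{sec:inst}.

\section{Analysis Tools}\label{sec:tools}

The symbol $\int$ denotes the mean over the circle, and $\La=|\pa|$. The projections onto positive, negative, and zero wave numbers are $P_+,P_-,P_0$. The letter $N$ denotes absolute exponents, which may change from line to line. Finitely many of them occur, and $s_0$ is an absolute constant much larger than all of them. Implicit constants may depend on the Sobolev index $s$.

\subsection{Paraproducts}
We use Bony's paraproduct \cite{Bony} in the form
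\[
T_fg=\sum_{4|p|\le|k|-2}\hat f_p\,\hat g_k\,w^{k+p}.
\]
It preserves the span of the modes $k\ge2$ and the span of the modes $k\le-2$. An operator has order $m$ if it maps $H^{r+m}$ to $H^r$ for all $r$. Let $f$ and $g$ be bounded in $H^6$. On the modes $k\ge2$,
\begin{equation}\label{para1}
T_f,\qquad T_fT_g-T_{fg},\qquad [T_f,\La^m]-im\,T_{f_\al}\La^{m-1}
\qquad\text{have orders } 0,\ -2,\ m-2 .
\end{equation}
Moreover, for $r\ge0$,
\begin{equation}\label{para2}
\|fg-T_fg-T_gf\|_{H^{r+2}}\lesssim\|f\|_{H^6}\|g\|_{H^r},\qquad \|fg-T_fg\|_{H^1}\lesssim\|f\|_{H^6}\|g\|_{H^{-2}} .
\end{equation}
These standard rules follow from Young's inequality and the Taylor expansion of $(k+p)^m$. We use them together with the usual tame estimates for products and analytic functions.

\subsection{Power series}
Let $\cK=\{\ka=(k,\si):k\in\mathbb Z,\ |k|\ge2,\ \si=\pm1\}$, and put
\[
\om_\ka=\si\sqrt{|k|-1},\qquad -\ka=(-k,-\si).
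\]
For $U\in\mathbb C^{\cK}$ let $\|U\|_s^2=\frac12\sum|k|^{2s}|U_\ka|^2$ and $U_\si=\sum_{k\ge2}U_{k,\si}w^k$. We call $U$ \emph{real} if $U_{-\ka}=\overline{U_\ka}$. Let $\cO$ be the set of rapidly decreasing $U$, real or not, with $\|U\|_{s_0}<\delta$. The small radius $\delta$ may depend on $s$.

All our functions of real $U$ extend holomorphically to $\cO$. In formulas, $\bar f$, $\Re f$ and $|f|^2$ stand for the holomorphic extensions of these quantities. We write $O_d$ for a Taylor series in $U$ that starts in degree at least $d$. The monomial $U_{\ka_1}\cdots U_{\ka_d}$ has \emph{wave number} $\sum k_j$ and \emph{frequency} $\sum\om_{\ka_j}$.

\begin{lemma}\label{lem:schwarz}
Let $R$ be holomorphic on $\cO$, with values in a Banach space, and suppose $\|R(U)\|\lesssim\|U\|_s^j$. Then each Taylor term of $R$ obeys the same bound. If $R=O_d$ with $d\ge j$, then $\|R(U)\|\lesssim\|U\|_{s_0}^{d-j}\|U\|_s^j$.
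\end{lemma}
\begin{proof}
Apply Cauchy's estimates and the Schwarz lemma to $\tau\mapsto R(\tau U)$ on the disc $|\tau|<\delta/\|U\|_{s_0}$.
\end{proof}

The following classes are variants of those of Delort and Szeftel \cite{DS}. A homogeneous function
\[
\sum f(\ka_1,\dots,\ka_d)\,U_{\ka_1}\cdots U_{\ka_d}\,w^{k_1+\dots+k_d}
\]
with symmetric symbol $f$ is \emph{tempered} if $|f|\lesssim\max|k_j|^N$. It is \emph{classical} if, for some absolute $m\in\frac12\mathbb Z$ and every $J$,
\begin{equation}\label{exp}
f=\sum_{j<J}f_j\,|k_1|^{m-j/2}+O\big(|k_1|^{m-J/2}\mu^{N_J}\big),\qquad |f_j|\lesssim\mu^{N_j}.
\end{equation}
Here $|k_1|$ is the largest of the $|k_j|$, $\mu$ is the second largest, and $f_j$ may depend on everything except $|k_1|$. We apply the same words to maps into $\mathbb C^\cK$, and term by term to Taylor series. A tempered homogeneous map of degree $d$ is bounded from $H^{r+N}$ to $H^r$.

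A \emph{form of order $m$}, where $m=2s+O(1)$, is a scalar polynomial
\[
F(U)=\sum_{k_1+\dots+k_d=0}f(\ka_1,\dots,\ka_d)\,U_{\ka_1}\cdots U_{\ka_d}
\]
whose symbol satisfies \eqref{exp} in the following sense. Now $k_1\ge k_2$ are the two wave numbers of largest modulus, $\mu$ is the third largest modulus ($\mu=2$ if $d=2$), and $f_j$ depends on $\si_1,\si_2,\ka_3,\dots,\ka_d$. We require $N_J$ to be independent of $s$ once $s$ is large in terms of $J$. Only boundedly many terms of \eqref{exp} are ever used. We say that $F$ is \emph{diagonal} if $f_0=0$ whenever $\si_1=\si_2$. By Young's inequality, on $\cO$,
\begin{equation}\label{young}
\begin{aligned}
|F(U)|&\lesssim\|U\|_s^2&&\text{if }m=2s,\\
|dF(U)[X]|&\lesssim\|U\|_s\|X\|_{s-1}+\|U\|_s^2\|X\|_{s_0-1}&&\text{if }m=2s-1 .
\end{aligned}
\end{equation}
If $|f|\lesssim|k_1|^{m+N}$, then \eqref{exp} is automatic where $\mu^N\gtrsim|k_1|$, after increasing $N_J$. It therefore only has to be checked where $|k_1|\gg\mu^N$.

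\begin{lemma}\label{lem:class}
\begin{enumerate}
\item Classical functions are preserved by products, paraproducts, composition, and the multipliers $P_\pm$, $P_0$, $\pa$, $\La^{\pm1/2}$, $(\La-1)^{\pm1/2}$.
\item If $\chi$ is tempered and $f,g$ are classical, then $\int\chi\,\La^sf\,\La^sg$ is a form. Inserting classical maps into the arguments of a form gives a form.
\item Every form of order $2s$ equals $\sum_{\si,\si'}\int\chi_{\si\si'}(U)\La^sU_\si\La^s\bar U_{\si'}$ plus a form of order $2s-\frac12$, with tempered $\chi_{\si\si'}$. If the form is diagonal, only $\si=\si'$ occurs.
\item If a form satisfies $|F(U)|\lesssim\|U\|_r^2$ on $\cO$, where $r\in s+\frac14\mathbb Z$ and $r\geq s_0$, then it has order $2r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Where $|k_1|\gg\mu^N$, each cutoff that involves $k_1$ is constant. Each multiplier that involves $k_1$ is evaluated at $k_1+p$ with $|p|\le d\mu$, and can be expanded by the binomial series. This proves (1). It also handles those terms in (2) for which $k_1$ and $k_2$ enter different arguments, neither of them $\chi$. The other terms are $O(|k_1|^{s+N}\mu^{s+N})$, which is $O(|k_1|^{2s-J}\mu^{2N+J})$ for large $s$. They belong to the remainder.

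For (3), take the symbol of $\chi_{\si\si'}$ to be the appropriate constant multiple of $f_0$ at $(\si_1,\si_2)=(\si,-\si')$. For (4), polarization on single modes gives $|f|\lesssim\prod|k_j|^r$. Letting $k_1\to\infty$ with $\ka_3,\dots,\ka_d$ fixed shows that $f_j=0$ for $m-j/2>2r$.
\end{proof}

\begin{lemma}\label{lem:div}
Let $D=\om_{\ka_1}+\dots+\om_{\ka_d}$ with $d\le6$. If $D\neq0$, then $|D|\gtrsim\max|k_j|^{-N}$. If $D=0$, then $k_1+\dots+k_d\equiv d\pmod 2$.
\end{lemma}
\begin{proof}
The number $D$ is an algebraic integer with at most $2^d$ conjugates, each of modulus at most $d\max|k_j|^{1/2}$. If $D\ne0$, their product is a nonzero integer. If $D=0$, then $\frac12\sum(|k_j|-1)=-\sum_{i<j}\om_{\ka_i}\om_{\ka_j}$ is a rational algebraic integer, hence an integer.
\end{proof}

In particular, no monomial of degree three or five has both wave number and frequency equal to zero.

\section{Riemann Mapping Coordinates}\label{sec:RM}

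We use the following local theory \cite[Theorem 3.2]{BMSW}. Smooth data bounded by a chord-arc curve give a unique smooth solution of \eqref{zeq}. It can be continued as long as $\|z_t\|_{H^{9/2}}$, $\|z_{tt}\|_{H^4}$ and the chord-arc constant remain bounded.

Write $Z=\sum_{k\ge0}c_kw^{k+1}$ and $V=\sum_{k\ge1}v_kw^{k-1}$. Define a real $U$ by
\[
c_k=U_{k,+}+U_{k,-},\qquad v_k=i\sqrt{k-1}\,(U_{k,+}-U_{k,-}),\qquad k\ge2 .
\]
Our normalization says that the integrals over $\mathbb D$ of $|Z_w|^2$, $Z|Z_w|^2$ and $V|Z_w|^2$ are $\pi$, $0$ and $0$. The linearizations of these three conditions are $c_0=1$, $c_1=0$ and $v_1=0$. By the implicit function theorem, $c_0-1,c_1,v_1$ are holomorphic functions of small $U\in H^3$, and they are $O_2$. By rotation invariance their monomials have wave numbers $0,1,1$. Hence $Z/w$ and $wV$ are classical, and $\cN_s\approx\|U\|_s$ for real $U\in\cO$.

Write $z=Z(t,e^{ih(t,\al)})$, $b=h_t\circ h^{-1}$, $\cA=(\mathfrak ah_\al)\circ h^{-1}$ and $D_t=\partial_t+b\pa$. Then \eqref{zeq} becomes
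\begin{equation}\label{ZV}
D_tZ=\bar V,\qquad D_tV=i\cA\bar Z_\al-\bar Z+G,\qquad G(w)=\frac1{2\pi i}\oint_{|\xi|=1}\frac{\bar Z(\xi)\,dZ(\xi)}{Z(\xi)-Z(w)}\quad(|w|<1).
\end{equation}
As in \cite[Section 7]{BMSW}, with $\Pi f=\Re(P_0f+2P_-f)$,
\begin{equation}\label{bA}
b=\Pi(\bar V/Z_\al),\qquad \cA_1:=\cA|Z_\al|^2=\Pi(-i\bar VV_\al-i\bar ZZ_\al).
\end{equation}
Indeed, $b=(\bar V-Z_t)/Z_\al$, and $Z_t/Z_\al$ is holomorphic and purely imaginary at $w=0$. Also $i\cA_1-\bar VV_\al-\bar ZZ_\al=Z_\al(V_t-G)-Z_tV_\al$ is holomorphic and vanishes at $w=0$.

\begin{lemma}\label{lem:G}
The function $wG$ is classical, and $\|G\|_{H^s}\lesssim\|U\|_s$ on $\cO$ for $s\ge s_0$.
\end{lemma}
\begin{proof}
Since $\bar Z$ has only negative wave numbers, we may subtract $d\xi/(\xi-w)$ from the kernel. Integration by parts then gives
\[
G=\sum_{l\ge0}(l+1)\,\bar c_l\,[\xi^{l+1}]\log\Big(1+\sum_{k\ge0}c_k'\sum_{i+j=k}w^i\xi^j\Big),
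\]
where $c_0'=c_0-1$, $c_k'=c_k$ otherwise, and $[\xi^n]$ extracts a coefficient. In the $d$th power, the product $c'_{k_1}\cdots c'_{k_d}$ is multiplied by $w^{k_1+\dots+k_d-l-1}$ and by the number of solutions of $j_1+\dots+j_d=l+1$ with $0\le j_i\le k_i$. Let $k_1$ be the largest $k_i$. This number is at most $\prod_{i\ge2}(k_i+1)$, is independent of $k_1$ for $k_1>l$, and vanishes for $l\ge\sum k_i$. So $wG$ is classical. By Young's inequality the $d$th power contributes at most $Cd^{s}(C\delta)^{d-1}\|U\|_s$ to the $H^s$ norm.
\end{proof}

The modes $k\ge2$ of \eqref{ZV} define a classical holomorphic vector field on $\cO$. We denote differentiation along it by $\cL$, so that $D_t=\cL+b\pa$. Linearizing \eqref{ZV} gives $\dot c_k=v_k$ and $\dot v_k=-(k-1)c_k$. Thus the linear part $\cL_1$ of $\cL$ multiplies each monomial by $i$ times its frequency. Every real $U\in\cO$ is the datum of a solution. So identities that hold along solutions hold on all of $\cO$, and hold for Taylor series.

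The tame estimates give $\|b\|_{H^{s-1/2}}+\|\cA_1-1\|_{H^{s-1/2}}+\|\cL U\|_{s-1}\lesssim\|U\|_s$. Since $h_t=b(t,h)$, the local theory shows that a solution continues smoothly as long as $\|U\|_{s_0}$ stays small.

\begin{proposition}\label{prop:sym}
There is a classical map $u=U+O_2$, preserving reality, such that on $\cO$, for $s\ge s_0$, we have $\|u\|_s\approx\|U\|_s$ and
\begin{equation}\label{ueq}
(\cL+T_b\pa)u_\si=i\si T_{\sqrt\cA}\La^{1/2}u_\si+T_eu_\si+R_\si,\qquad \|R_\si\|_{H^{s+1/2}}\lesssim\|U\|_s .
\end{equation}
Here $e$ is bounded in $H^6$ and $e+\bar e=-\frac32b_\al$.
\end{proposition}
\begin{proof}
Let $\cD=\cL+T_b\pa$. We write $\simeq_r$ for equality on the modes $k\ge2$ up to an error whose $H^r$ norm is $O(\|U\|_s)$. Paraproducts $T_fg$ with $g$ antiholomorphic do not contribute to these modes. So \eqref{bA} and \eqref{para2} give
\[
b\simeq_{s+1}T_{1/\bar Z_\al}V,\qquad \cA_1\simeq_s iT_{\bar V_\al}V,\qquad 1/Z_\al\simeq_{s+1}-T_{Z_\al^{-2}}Z_\al .
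\]
The last relation comes from applying \eqref{para2} to $Z_\al\cdot Z_\al^{-1}=1$. Insert these in \eqref{ZV}, where $i\cA\bar Z_\al=i\cA_1/Z_\al$, and use Lemma \ref{lem:G}. With $\varrho=V_\al/\bar Z_\al+\bar V_\al/Z_\al$ we obtain
\[
\cD Z\simeq_{s+1/2}-T_{Z_\al/\bar Z_\al}V,\qquad \cD V\simeq_s-T_\varrho V+T_{\cA_1/Z_\al^2}\La Z .
\]
Let $\zeta=\sum_{k\ge2}c_kw^k$, $\eta=\sum_{k\ge2}(k-1)^{-1/2}v_kw^k$ and $\beta=Z_w/\overline{Z_w}$. From now on $\simeq$ means $\simeq_{s+1/2}$. By \eqref{para1}, modulo operators of one order lower,
\begin{equation}\label{comm}
[\cD,\La^m]=-mT_{b_\al}\La^m,\qquad [\cD,T_f]=T_{D_tf}.
\end{equation}
Therefore
\[
\cD\zeta\simeq-iT_b\zeta+T_\beta\La^{1/2}\eta,\qquad \cD\eta\simeq T_{ib-\varrho+b_\al/2}\,\eta-T_{\cA/\beta}\La^{1/2}\zeta .
\]
Put $g=|Z_\al|\cA^{-1/4}$, $X=T_{g\sqrt\cA}\zeta$ and $Y=T_{g\beta}\eta$. Then
\[
\cD X\simeq T_{e_1}X+T_{\sqrt\cA}\La^{1/2}Y,\qquad \cD Y\simeq T_{e_2}Y-T_{\sqrt\cA}\La^{1/2}X,
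\]
where $e_1=D_t\log(g\sqrt\cA)-ib$ and $e_2=D_t\log(g\beta)+ib-\varrho+\frac12b_\al$. Differentiating $D_tZ=\bar V$ in $\al$ gives $D_t\log|Z_\al|^2=\varrho-2b_\al$. Hence $e:=\frac12(e_1+e_2)=\frac12D_t\log\beta-\frac34b_\al$. As $\beta\bar\beta=1$, we have $e+\bar e=-\frac32b_\al$.

The functions $W_\si=\frac12(X-i\si Y)=U_\si+O_2$ satisfy
\[
\cD W_\si\simeq i\si T_{\sqrt\cA}\La^{1/2}W_\si+T_eW_\si+T_{(e_1-e_2)/2}W_{-\si}.
\]
The last term is removed by setting
\[
u_\si=W_\si+T_{(e_1-e_2)/(4i\si\sqrt\cA)}\La^{-1/2}W_{-\si}.
\]
This gives \eqref{ueq}. The negative modes of $u$ are defined by conjugation. The map $u$ is classical by Lemma \ref{lem:class}, and $\|u-U\|_s\lesssim\|U\|_{s_0}\|U\|_s$ by Lemma \ref{lem:schwarz}.
\end{proof}

\section{The Normal Form Transformation}\label{sec:nf}

The transformations in this section are allowed to lose a fixed number of derivatives.

\begin{lemma}\label{lem:PD}
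There are a tempered polynomial map $a=U+O_2$, preserving reality, and a real function $\theta$, with $\theta-\al=O_1$ a tempered polynomial, such that
\begin{align}
\cL a_\ka&=i\om_\ka a_\ka+\cR_{3,\ka}(a)+\cR_{5,\ka}(a)+O_6,\label{aeq}\\
D_t\theta&=B_2(a,\theta)+B_3(a,\theta)+O_4.\label{theq}
\end{align}
Here $\cR_d$ and $B_d$ are tempered and homogeneous of degree $d$. The monomials of $\cR_{d,\ka}$ have wave number $k$, frequency $\om_\ka$, and purely imaginary coefficients. The function $B_d$ is real, and is a sum of terms $a_{\ka_1}\cdots a_{\ka_d}e^{i(k_1+\dots+k_d)\theta}$ of frequency zero.
\end{lemma}
\begin{proof}
This is the Poincar\'e--Dulac procedure. Proceeding by degree, we remove each monomial of frequency $D\neq\om_\ka$ from \eqref{aeq} by adding to $a_\ka$ that term divided by $-i(D-\om_\ka)$. We remove each monomial of frequency $D\ne0$ from \eqref{theq} in the same way, dividing by $-iD$. By Lemma \ref{lem:div} the corrections are tempered, and nothing remains in degrees $2$ and $4$ of \eqref{aeq}. Nothing remains in degree $1$ of \eqref{theq}, since $\om_\ka\ne0$.

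Reflection in the real axis combined with time reversal is a symmetry of \eqref{EP}. It acts by $c_k\mapsto\bar c_k$, $v_k\mapsto-\bar v_k$, that is, by $U_\ka\mapsto\overline{U_\ka}$. So the vector field has purely imaginary coefficients. By induction, $a$ has real coefficients and $\cR_d$ has purely imaginary ones.
\end{proof}

We abbreviate the indices $(3,+)$ and $(9,+)$ by $3$ and $9$.

\begin{proposition}\label{prop:coef}
For $\ka=(k,\si)$ with $k\ge2$ we have $\cR_{3,\ka}=i\sum_{\ka'}n_{\ka\ka'}|a_{\ka'}|^2a_\ka$. The sum is over $\ka'=(j,\si')$ with $j\ge2$, and
\begin{equation}\label{n}
n_{\ka\ka'}=\Big(1-\frac{\delta_{\ka\ka'}}2\Big)\frac{k\,(2\om_\ka\om_{\ka'}-1)\,(\min(j,k)-1)}{2\om_\ka}.
\end{equation}
Moreover,
\begin{equation}\label{B}
B_2=-\sum_{k\ge2,\ \si}\om_\ka^3|a_\ka|^2,\qquad B_3=-16\sqrt2\,\Re\big(a_3^2\bar a_9e^{-3i\theta}\big)+B_3',
\end{equation}
where each monomial of $B_3'$ contains a factor other than $a_3,\bar a_3,a_9,\bar a_9$.
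\end{proposition}
\begin{proof}
We compute with formal power series in $a$, and write $\partial_t$ or a dot for $\cL$. Let $\fm^p$ be the set of series in which every monomial has at least $p$ factors of negative wave number, and let $\fm=\fm^1$. A series of negative wave number lies in $\fm$, so $\cL$ preserves $\fm^p$. Congruence modulo $\fm^2$ is denoted by $\equiv$.

\emph{Step 1: the Schwarz function.} Since $Z=w+O_1$, we may take $z=Z(w)$ as the independent variable. Each monomial in $a$ is then multiplied by a Laurent polynomial in $z$, and holomorphic functions contain no negative powers of $z$. For a Laurent series $f$, let $f_\pm$ be its parts with positive and negative powers, and let $f^*$ be the series with conjugate coefficients. Write
\[
\bar Z=S(z),\qquad V=\Phi'(z),\qquad \Phi=\Phi_+,\qquad \Xi=\Phi^*(S).
\]
Then $z=S^*(S)$ and $\bar V=(\Phi^*)'(S)$. Residues are invariant under the change of variable. So the area, the center of mass, and the definition of $G$ give
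\[
S=\frac1z+M',\qquad M=\sum_{l\ne0}M_lz^l,\qquad M_{-1}=0,\qquad G=M_+' .
\]
The coefficients of $z^l$ in $M$ and $\Phi$ have wave number $l$. Hence the coefficients of $M_-$, $M_+^*$ and $\Phi^*$ lie in $\fm$. Inverting $Z$ to first order gives
\begin{equation}\label{Mlin}
kM_k=a_{k,+}+a_{k,-}+O_2,\qquad |k|\ge2 .
\end{equation}

In the variable $z$ we have $D_t=\partial_t+\bar V\partial_z$. The equation $D_t\bar Z=V$ reads $S_t=V-\bar VS'$, that is,
\begin{equation}\label{kin}
M_t=\Phi-\Xi+\text{const}.
\end{equation}
Here and below, ``const'' means independent of $z$. Eliminating $\cA$ between the second equation of \eqref{ZV} and its conjugate gives
\[
D_tV+S-G+S'\,(D_t\bar V+z-\bar G)=0.
\]
Integrating in $z$ gives Bernoulli's law
\[
\Phi_t+\Phi^*_t(S)+V\bar V+zS-M_+-M_+^*(S)=\text{const}.
\]
Now $\Xi_t=\Phi_t^*(S)+V\bar V-\bar V^2S'$, and $\bar V^2\equiv0$. Together with \eqref{kin} this yields
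\begin{equation}\label{bern}
M_{tt}+2\Xi_t+zM'-M_+-M_+^*(S)\equiv\text{const}.
\end{equation}

\emph{Step 2: the moment equations.} Let $S_0=1/z+M_+'$, so that $S-S_0\in\fm$. Put $L(x)=zx-\log(zx)-M_-^*(x)$. The relation $z=1/S+(M^*)'(S)$ shows, by differentiation in $z$, that
\[
M_+^*(S)=L(S)-M+\text{const}.
\]
It also shows that $L'(S)=(M_+^*)'(S)\in\fm$. Hence $L(S)\equiv L(S_0)$. But $L(S_0)$ contains no negative powers of $z$, because $zS_0$ and $1/S_0$ contain none. So the negative part of $M_+^*(S)\equiv M_+^*(S_0)$ is $-M_-$ modulo $\fm^2$. By \eqref{kin}, the negative part of $\Xi\equiv\Phi^*(S_0)$ is $-\partial_tM_-$.

Define the Faber polynomials $\cF_j$ by $\log\big(\xi(S_0(\xi)-x)\big)=-\sum_{j\ge1}\cF_j(x)\xi^j/j$. We have
\[
\xi\big(S_0(\xi)-S_0(z)\big)=(1-\xi/z)(1-\Gamma),\qquad \Gamma=\sum_{l\ge2}lM_l\Gamma_l,\qquad \Gamma_l=\sum_{n=1}^{l-1}z^{l-n}\xi^n .
\]
Consequently
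\begin{equation}\label{grunsky}
\cF_j(S_0(z))=z^{-j}+\sum_{k\ge1}g_{jk}z^k,\qquad g_{jk}=j\,[z^k\xi^j]\big(\Gamma+\tfrac12\Gamma^2+\cdots\big).
\end{equation}
Since $S_0=1/z+O_1$, a series in nonnegative powers of $S_0$ is determined up to a constant by its negative part in $z$. Thus, up to constants,
\begin{equation}\label{faber}
M_+^*(S_0)\equiv-\sum_jM_{-j}\cF_j(S_0),\qquad \Phi^*(S_0)\equiv-\sum_j\dot M_{-j}\cF_j(S_0).
\end{equation}
The coefficients of $z^{-j}$ and $z^k$ in \eqref{bern} are therefore
\begin{align}
\ddot M_{-j}+(j-1)M_{-j}&\equiv0,\label{minus}\\
\ddot M_k+(k-1)M_k&\equiv\sum_{j\ge2}\big(2\partial_t(\dot M_{-j}g_{jk})-M_{-j}g_{jk}\big).\label{plus}
\end{align}

\emph{Step 3: the cubic normal form.} The right side of \eqref{plus} lies in $\fm$, and there are no three-wave resonances. So for $j,k\ge2$ the quadratic part of $M_{-j}$ lies in $\fm^2$, and that of $M_k$ lies in $\fm$. By \eqref{Mlin} and \eqref{aeq}, for either sign of $k$, the cubic part of frequency $\om_\ka$ in $\ddot M_k+(|k|-1)M_k$ is $2i\om_\ka\cR_{3,\ka}/k$. Hence $\cR_{3,\ka}\in\fm^2$ for $k<0$, and $\cR_{3,\ka}\in\fm$ for $k>0$.

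Let $k>0$. Conjugating the first statement and using the second, we see that each monomial of $\cR_{3,\ka}$ has the form $a_{\ka_1}a_{\ka_2}\bar a_{\ka'}$ with $k_1,k_2,j>0$. The resonance conditions say that the pairs $(\om_{\ka_1},\om_{\ka_2})$ and $(\om_\ka,\om_{\ka'})$ have the same sum and the same sum of squares. So they coincide up to order, and the monomial is $|a_{\ka'}|^2a_\ka$.

Modulo $\fm^2$, the cubic part of the right side of \eqref{plus} comes only from $\frac12\Gamma^2$ in \eqref{grunsky}, with every $M_l$ replaced by its linear part. Since $[z^k\xi^j]\Gamma_k\Gamma_j=\min(j,k)-1$, the coefficient of $|a_{\ka'}|^2a_\ka$ there is
\[
(1-\tfrac12\delta_{\ka\ka'})\,(1-2\om_\ka\om_{\ka'})\,(\min(j,k)-1).
\]
On the left side it is $-2\om_\ka n_{\ka\ka'}/k$. This proves \eqref{n}.

\emph{Step 4: the drift.} Let $K=\bar V/z$, which lies in $\fm$, and let $K_d$ be its part of degree $d$ as a function of $(a,z)$. Use \eqref{faber} and differentiate the generating function of the $\cF_j$ in $x$. This gives
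\begin{equation}\label{K}
K\equiv-\sum_jj\dot M_{-j}\,[\xi^j]\frac{\xi/z}{(1-\xi/z)(1-\Gamma)} .
\end{equation}
Write $\log Z=i\theta+\ell(a,\theta)$, where $\ell=\ell_1+\ell_2+\cdots$. The equation $D_t\log Z=K$ becomes
\[
i(B_2+B_3)+\cL\ell+B_2\,\partial_\theta\ell=K(a,e^{i\theta+\ell})+O_4 ,
\]
with $\cL$ acting at fixed $\theta$. In degree one this gives $\ell_1\in\fm$. In degree two it gives $iB_2+\cL_1\ell_2\equiv K_2$. So $\ell_2$ has frequency zero modulo $\fm$.

In degree three, the left side consists of $iB_3$ and terms of nonzero frequency. The right side is $K_3+\ell_2\,z\partial_zK_1$ modulo $\fm^2$, and the second term has nonzero frequency modulo $\fm^2$. Therefore, for $d=2,3$, the function $iB_d$ is congruent to the zero frequency part of $K_d(a,e^{i\theta})$.

By \eqref{minus}, the cubic terms of $M_{-j}$ have frequencies $\pm\sqrt{j-1}\ne0$ modulo $\fm^2$. Together with Step 3, this allows us to replace $lM_l$ by $\sum_\si a_{l,\si}$ and $-j\dot M_{-j}$ by $-i\sum_{\si'}\om_{\ka'}\bar a_{\ka'}$ in \eqref{K}. We find
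\[
K_2\equiv-i\sum_{\ka,\ka'}\om_{\ka'}(\min(j,k)-1)\,a_\ka\bar a_{\ka'}z^{k-j}.
\]
The frequency vanishes only for $\ka=\ka'$. Since $B_2$ is real and lies in $\fm$, it has no terms in $\fm^2$. This gives the formula for $B_2$.

The only cubic monomials of frequency zero in $a_3,\bar a_3,a_9,\bar a_9$ are $a_3^2\bar a_9$ and its conjugate. As $\Gamma_3=z^2\xi+z\xi^2$, the coefficient of $a_3^2\bar a_9$ in $K_3$ is
\[
-i\om_9\,[\xi^9]\frac{\xi/z}{1-\xi/z}\,\Gamma_3^2=-8\sqrt2\,i\,z^{-3}.
\]
This gives the formula for $B_3$.
\end{proof}

\section{Energy Estimates}\label{sec:energy}

Throughout this section $s$ is large and $U\in\cO$. Put
\[
\gamma_s=2s+\tfrac12,\qquad E^s_{\si\si'}[\chi]=\int\chi\,\La^su_\si\,\La^s\bar u_{\si'},\qquad E^s[\chi]=\sum_\si E^s_{\si\si}[\chi].
\]
The weight $\chi$ may be a function of $(U,\al)$ or, along a solution, a function of $(t,\al)$.

\begin{lemma}\label{lem:weight}
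If $\|\chi\|_{H^6}\lesssim1$, then
\begin{equation}\label{weight}
\cL E^s_{\si\si}[\chi]=E^s_{\si\si}[D_t\chi-\gamma_sb_\al\chi]+O(\|U\|_{s-1/4}^2).
\end{equation}
If also $\|D_t\chi\|_{L^\infty}\lesssim1$, then $|\cL E^s_{\si,-\si}[\chi]|\lesssim\|U\|_{s+1/4}^2$.
\end{lemma}
\begin{proof}
Let $f=\La^su_\si$. Use \eqref{ueq} with index $s-\frac14$, commute with $\La^s$ by \eqref{para1} and \eqref{comm}, and replace paraproducts by products using \eqref{para2}. This gives
\[
D_tf=i\si\sqrt\cA\,\La^{1/2}f+(e-sb_\al)f+R,\qquad\|R\|_{H^{1/4}}\lesssim\|U\|_{s-1/4},
\]
and the conjugate equation for $\bar f$. Hence
\[
\cL\!\int\chi f\bar f=\int\big(D_t\chi+(b_\al+e+\bar e-2sb_\al)\chi\big)f\bar f+i\si\!\int\bar f\,[\chi\sqrt\cA,\La^{1/2}]f+\int\chi(R\bar f+f\bar R).
\]
The commutator maps $H^{-1/4}$ to $H^{1/4}$, and $e+\bar e=-\frac32b_\al$. This proves \eqref{weight}. In the mixed case the terms containing $\La^{1/2}$ do not cancel, and we bound them by $\|U\|_{s+1/4}^2$.
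\end{proof}

\begin{lemma}\label{lem:form}
If $F$ is a diagonal form of order $2s$, then $|F(u)|+|\cL(F(u))|\lesssim\|U\|_s^2$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:class}(3) twice. It writes $F(u)$ as a sum of terms $E^s_{\si\si}[\chi]$, terms $E^{s-1/4}_{\si\si'}[\chi]$, and a form of order $2s-1$ in $u$. The weights are tempered polynomials in $u$, so Lemma \ref{lem:weight} handles the first two kinds of terms. For the last we use \eqref{young} and $\|\cL u\|_{s-1}\lesssim\|U\|_s$.
\end{proof}

\begin{lemma}\label{lem:hom}
Let $Q$ be a form of degree $d\in\{3,4,5\}$ and order $m$, with no monomials of frequency zero. Then $F=-\cL_1^{-1}Q$ is a diagonal form of order $m+\frac12$. If no sum of $d-2$ frequencies $\om_\ka$ vanishes, then $F$ is a diagonal form of order $m$.
\end{lemma}
\begin{proof}
We divide the symbol by $-iD$, where $D=\om_{\ka_1}+\om_{\ka_2}+D'$ and $D'=\sum_{j\ge3}\om_{\ka_j}$. By Lemma \ref{lem:div} it suffices to expand $1/D$ where $k_1\gg\mu^N$. Write $k_2=-k_1-p$. There are three cases.

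If $\si_1=\si_2$, then $|D|\approx k_1^{1/2}$, and $1/D$ has an expansion \eqref{exp} of order $-\frac12$. If $\si_1=-\si_2$ and $D'\ne0$, then $|\om_{\ka_1}+\om_{\ka_2}|\lesssim\mu k_1^{-1/2}\ll|D'|$. The geometric series gives an expansion of order $0$. If $\si_1=-\si_2$ and $D'=0$, then either $p=0$ and the symbol of $Q$ vanishes, or
\[
1/D=-\si_1\big(\sqrt{k_1-1}+\sqrt{k_1+p-1}\big)/p,
\]
which has order $\frac12$.
\end{proof}

We will also use the identity
\begin{equation}\label{jac}
(D_t-\gamma b_\al)\,\theta_\al^{-\gamma}=-\gamma\,\theta_\al^{-\gamma-1}\,\pa D_t\theta ,
\end{equation}
which follows from $[\pa,D_t]=b_\al\pa$.

\begin{proposition}\label{prop:energy}
There is a functional $\mathcal E_s$ on $\cO$ such that
\[
\mathcal E_s=\|U\|_s^2+O(\|U\|_{s_0}\|U\|_s^2)\quad\text{for real }U,\qquad |\cL\mathcal E_s|\lesssim\|U\|_{s_0}^3\|U\|_s^2 .
\]
On the invariant subspace where $U_\ka=0$ for odd $k$, there is such a functional with $|\cL\mathcal E_s|\lesssim\|U\|_{s_0}^4\|U\|_s^2$.
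\end{proposition}
\begin{proof}
Let $E^{(2)}=E^s[\theta_\al^{-\gamma_s}]$. By Lemma \ref{lem:class}, all Taylor terms that occur below are forms. Since $B_2$ does not depend on $\theta$, we have $\pa D_t\theta=O_3$. By \eqref{weight} and \eqref{jac},
\begin{equation}\label{split}
\cL E^{(2)}=R'+R'',\qquad R'=O_5,\qquad |R'|\lesssim\|U\|_s^2,\qquad |R''|\lesssim\|U\|_{s-1/4}^2 .
\end{equation}
The quadratic part of $E^{(2)}$ is $\sum_{k\ge2,\si}k^{2s}U_\ka\bar U_\ka$, which $\cL_1$ annihilates. So $\cL E^{(2)}=Q_3+O_4$. By Lemmas \ref{lem:schwarz} and \ref{lem:class}(4), $Q_3$ has order $2s-\frac12$. By Lemmas \ref{lem:div} and \ref{lem:hom}, $F_3=-\cL_1^{-1}Q_3$ is a diagonal form of order $2s-\frac12$.

Let $E^{(3)}=E^{(2)}+F_3(u)$. By Lemma \ref{lem:form} with index $s-\frac14$, the splitting \eqref{split} holds for $E^{(3)}$ too. Thus $\cL E^{(3)}=Q_4+O_5$, where $Q_4$ has order $2s-\frac12$.

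We claim that $Q_4$ has no monomials of frequency zero. By Proposition \ref{prop:coef}, the formal series $I=\sum_{k\ge2,\si}k^{2s}a_\ka\bar a_\ka$ satisfies $\cL I=O_6$. Write $E^{(3)}-I=I_3+I_4+O_5$. Then $\cL_1I_3=0$, so $I_3=0$ by Lemma \ref{lem:div}. Hence $Q_4=\cL_1I_4$, which proves the claim.

By Lemma \ref{lem:hom}, $F_4=-\cL_1^{-1}Q_4$ is a diagonal form of order $2s$. Let $\mathcal E_s=E^{(3)}+F_4(u)$. Then $\cL\mathcal E_s=O_5$, and $|\mathcal E_s|+|\cL\mathcal E_s|\lesssim\|U\|_s^2$ by Lemma \ref{lem:form}. Both assertions now follow from Lemma \ref{lem:schwarz}.

For the last statement, restrict all sums to even $k$. The quintic term $Q_5$ of $\cL\mathcal E_s$ has order $2s$. By Lemma \ref{lem:div}, it has no monomials of frequency zero, and no three even modes have frequencies that sum to zero. So $F_5=-\cL_1^{-1}Q_5$ is a diagonal form of order $2s$. Add $F_5(u)$ to $\mathcal E_s$ and argue as before.
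\end{proof}

\section{Long Time Well-posedness}\label{sec:long}

Fix an absolute $s_1>s_0$ so large that $a$, $\cR_3(a)$, $\cR_5(a)$ and the remainder in \eqref{aeq} are bounded maps from a ball of $H^{s_1}$ to $H^{s_0}$. Then fix $s_*\ge s_0+200(s_1-s_0)$, large enough that Section \ref{sec:energy} applies for $s\ge s_*$. From now on $U$ is real.

\begin{lemma}\label{lem:low}
Suppose that $\|U(0)\|_{s_*}\le C_0\ep$, where $C_0$ is fixed and $\ep$ is small. As long as $t\le\ep^{-3.1}$ and $\|U\|_{s_*}\le\ep^{-1}$ on $[0,t]$, the solution continues smoothly and
\begin{equation}\label{low}
\|U(t)\|_{s_0}\le2C_0\ep,\qquad \|U(t)\|_{s_1}\lesssim\ep^{0.99},\qquad \Big\|\big(|a_\ka(t)|-|a_\ka(0)|\big)_\ka\Big\|_{s_0}\lesssim\ep^{1.85}.
\end{equation}
\end{lemma}
\begin{proof}
Assume the first bound with $3C_0$ in place of $2C_0$. Interpolation gives the second. Since the $n_{\ka\ka'}$ are real, the linear and cubic terms of \eqref{aeq} do not change $|a_\ka|$. The other terms are $O(\ep^{4.95})$ in $H^{s_0}$, and integration gives the third bound. Finally $\|a-U\|_{s_0}\lesssim\ep^{1.98}$, so $\|U(t)\|_{s_0}\le C_0\ep+O(\ep^{1.85})$. The lemma follows by continuity and the continuation criterion of Section \ref{sec:RM}.
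\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
While Lemma \ref{lem:low} applies, Proposition \ref{prop:energy} and Gronwall's inequality for $\Re\mathcal E_s$ give
\[
\|U(t)\|_s\le2\|U(0)\|_s\,e^{C_s\ep^3t}.
\]
Take $s=s_*$. If $c$ is small, then $\cN_{s_*}(t)\le\ep^{1/2}$ for $t\le c\ep^{-3}\log(1/\ep)$. By continuity, Lemma \ref{lem:low} applies on this whole interval.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
The symmetry is preserved by uniqueness. It means that $Z$ and $V$ are odd, so $U_\ka=0$ for odd $k$. The second part of Proposition \ref{prop:energy} gives $|\frac d{dt}\Re\mathcal E_{s_*}|\lesssim(\Re\mathcal E_{s_*})^3$. Hence $\|U(t)\|_{s_*}\le2\|U(0)\|_{s_*}$ for $t\le c\ep^{-4}$, and the solution continues up to that time.
\end{proof}

\section{Instability}\label{sec:inst}

Fix $s\ge s_*$ and let $\lambda=\lceil\ep^{-20}\rceil$. We take the real datum whose only nonzero components with $k>0$ are
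\begin{equation}\label{data}
U_3=\ep,\qquad U_9=\sqrt{7/2}\;\ep,\qquad U_{\lambda,+}=\ep\lambda^{-s}.
\end{equation}
Then $Z$ and $V$ are polynomials and $\|U(0)\|_s\lesssim\ep$. Let $[0,T]$ be the maximal interval on which $t\le\ep^{-3.1}$ and $\|U(t)\|_{s_*}\le\ep^{-1}$. By Lemma \ref{lem:low}, the solution is smooth and satisfies \eqref{low} on $[0,T]$.

\subsection{The drift of the boundary}

\begin{proposition}\label{prop:drift}
Let $\nu=48\sqrt7\,\ep^3$ and $y=3\theta-2\arg a_3+\arg a_9+\frac\pi2$. On $[0,T]$,
\[
\|D_ty+\nu\sin y\|_{C^1_\al}\lesssim\ep^{7/2}.
\]
\end{proposition}
\begin{proof}
Let $a^\perp$ be the part of $a$ other than $a_3,\bar a_3,a_9,\bar a_9$. The last component in \eqref{data} is $O(\ep^3)$ in $H^{s_1}$. Quadratic monomials in the other two components have even wave numbers. So at $t=0$ we have $a_\ka=U_\ka+O(\ep^3)$ for $\ka=3,9$, and $\|a^\perp\|_{s_0}\lesssim\ep^2$. By \eqref{low}, $\|a^\perp(t)\|_{s_0}\lesssim\ep^{1.85}$ on $[0,T]$.

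The vectors $(3,\sqrt2)$ and $(9,2\sqrt2)$ are linearly independent. So a monomial in $a_3,\bar a_3,a_9,\bar a_9$ with zero wave number and zero frequency is a monomial in $|a_3|^2$ and $|a_9|^2$. Since $\cR_5$ has imaginary coefficients, $\Re(\bar a_\ka\cR_{5,\ka})$ vanishes for $\ka=3,9$ when $a^\perp=0$. For these $\ka$, therefore,
\[
\Big|\frac d{dt}|a_\ka|^2\Big|\lesssim\ep\big(\ep^4\|a^\perp\|_{s_0}+\|U\|_{s_1}^6\big)\lesssim\ep^{6.85}.
\]
It follows that $|a_3|^2=\ep^2+O(\ep^{3.75})$ and $|a_9|^2=\frac72\ep^2+O(\ep^{3.75})$.

Formula \eqref{n} gives
\[
n_{33}=\tfrac94\sqrt2,\qquad n_{39}=\tfrac{21}2\sqrt2,\qquad n_{93}=\tfrac{63}4\sqrt2,\qquad n_{99}=\tfrac{135}2\sqrt2 .
\]
By \eqref{aeq} and \eqref{B}, up to errors $O(\ep^{3.7})$,
\[
\frac d{dt}\arg a_\ka=\om_\ka+n_{\ka3}|a_3|^2+n_{\ka9}|a_9|^2\quad(\ka=3,9),\qquad B_2=-2\sqrt2\,|a_3|^2-16\sqrt2\,|a_9|^2 .
\]
Also $B_3=-16\sqrt2\,|a_3|^2|a_9|\sin y+B_3'$. The term $B_3'$ and the remainder in \eqref{theq} are $O(\ep^{3.85})$ in $C^1_\al$. Since $\om_9=2\om_3$, we obtain in $C^1_\al$
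\[
D_ty=\sqrt2\,\big(\tfrac{21}4|a_3|^2-\tfrac32|a_9|^2\big)-48\sqrt2\,|a_3|^2|a_9|\sin y+O(\ep^{3.7}).
\]
By the choice of the ratio $7/2$, the first term is $O(\ep^{3.75})$. The second term is $-\nu\sin y+O(\ep^{4})$.
\end{proof}

\subsection{Completion of the proof}

For $r\ge s_*$ and a smooth real $2\pi$-periodic function $\varphi$, let
\[
\cV_r[\varphi]=E^r\big[\varphi(y)\,\theta_\al^{-\gamma_r}\big].
\]
Then $\cV_r[1]\approx\|U\|_r^2$. By Proposition \ref{prop:drift},
\[
\frac{\pa D_t\theta}{\theta_\al}=\frac{\pa D_ty}{y_\al}=-\nu\cos y+O(\ep^{7/2}).
\]
Splitting at wave number $\ep^{-7}$ gives $\|U\|_{r-1/4}^2\le\ep^{7/2}\|U\|_r^2+\ep^{-14r}$. So \eqref{weight} and \eqref{jac} yield
\begin{equation}\label{virial}
\frac d{dt}\cV_r[\varphi]=\nu\,\cV_r\big[\gamma_r\varphi\cos y-\varphi'\sin y\big]+O\big(\ep^{7/2}\|U\|_r^2+\ep^{-14r}\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
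\emph{Step 1: an upper bound.} Take $\varphi=1$ in \eqref{virial}. Since $\cos y\le1$ and $\ep^{7/2}T\le1$, Gronwall's inequality gives
\[
\|U(t)\|_r^2\lesssim\big(\|U(0)\|_r^2+\ep^{-14r-3}\big)e^{\gamma_r\nu t}.
\]
For $r\ge2s$ we have $\|U(0)\|_r\approx\ep\lambda^{r-s}$, and the choice of $\lambda$ ensures that
\begin{equation}\label{big}
\ep^{-14r-3}=o\big(\ep^2\lambda^{2(r-s)}\big)\qquad\text{as }\ep\to0 .
\end{equation}
Hence
\begin{equation}\label{upper}
\|U(t)\|_r\lesssim\ep\lambda^{r-s}e^{(r+1/4)\nu t},\qquad r\ge2s .
\end{equation}

\emph{Step 2: a lower bound.} Let $r=2s$, $\gamma=\gamma_r$ and $x=\cos^2(y/2)$. Take $\varphi=x^n-\tau$, where $n\ge\gamma$ is an integer and $0<\tau<2^{-n}$ is so small that $\varphi$ has positive mean $\varphi_0$. Then
\begin{align*}
\gamma\varphi\cos y-\varphi'\sin y-(\gamma-1)\varphi
&=2(1-x)\big((n-\gamma)x^n+\gamma\tau\big)+x^n-\tau\\
&\ge\min\big((\gamma-1)\tau,\ 2^{-n}-\tau\big)>0,
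\end{align*}
as one sees by treating $x\le\frac12$ and $x\ge\frac12$ separately. This positive term absorbs the first error in \eqref{virial}, because $\ep^{7/2}\ll\nu$. Thus
\[
\frac d{dt}\cV_r[\varphi]\ge(\gamma-1)\nu\,\cV_r[\varphi]-C\ep^{-14r}.
\]
At $t=0$ we have $y=3\al+\text{const}+O(\ep)$, $\theta_\al=1+O(\ep)$ and $\|u-U\|_r\lesssim\ep\|U\|_r$. The $H^r$ norm is dominated by the single mode $\lambda$. So $\cV_r[\varphi](0)=(\varphi_0+o(1))\,\ep^2\lambda^{2s}$. By \eqref{big} and Gronwall's inequality,
\begin{equation}\label{lower}
\|U(t)\|_{2s}^2\gtrsim\cV_{2s}[\varphi](t)\gtrsim\ep^2\lambda^{2s}e^{(4s-1/2)\nu t}.
\end{equation}

\emph{Step 3: interpolation.} For $q\in\{s_*,s\}$ we have $\|U\|_{2s}^2\le\|U\|_q\|U\|_{4s-q}$. Combining \eqref{lower} with \eqref{upper} for $r=4s-q$ gives
\[
\|U(t)\|_q\gtrsim\ep\,\lambda^{q-s}\,e^{(q-3/4)\nu t},\qquad 0\le t\le T .
\]
For $q=s$ this implies the asserted exponential growth. For $q=s_*$ the left side is at most $\ep^{-1}$, which forces $T\le C_s\ep^{-3}\log(1/\ep)$. In particular $T<\ep^{-3.1}$ for small $\ep$. By the definition of $T$, it follows that $\|U(T)\|_{s_*}=\ep^{-1}$.
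\end{proof}

\section*{Notations}
\begin{itemize}
\item $Z,V$: the Riemann mapping and the conjugate velocity. For $b,\cA,G$ see \eqref{ZV}.
\item $U$: the linear normal modes, with indices $\ka=(k,\si)$ and frequencies $\om_\ka=\si\sqrt{|k|-1}$.
\item $\cL,\cL_1$: differentiation along the flow and along the linear flow; $D_t=\cL+b\pa$.
\item $u$: the symmetrized unknown of Proposition \ref{prop:sym}.
\item $a,\theta$: the normal form variables of Lemma \ref{lem:PD}.
\item $s_0<s_1<s_*$: absolute Sobolev indices; $\gamma_s=2s+\frac12$.
\end{itemize}

\end{document}
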